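\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bL}{\mathbf L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inte}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Infinitely many minimal spheres]{Degenerate maxima of area and infinitely many minimal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Multiplicity one in min-max theory can fail along a stable minimal sphere whose nearby leaves have mean curvature pointing away from it. We show that in a Riemannian $3$-sphere such a sphere forces infinitely many embedded minimal spheres, provided it is not crossed by two disjoint stable ones. We also show that every $3$-sphere of non-negative Ricci curvature with a stable minimal sphere contains embedded minimal spheres of arbitrarily large area.
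\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every Riemannian $3$-sphere contains an embedded minimal $2$-sphere, by the min-max theory of Simon-Smith \cite{Smi82}. Yau asked for four of them \cite[Problem 89]{Yau82}. Wang-Zhou found four when the metric is bumpy or has positive Ricci curvature \cite{WZ23}, and two for an arbitrary metric \cite{WZ26}. Very recently, four were obtained for all metrics in the preprints \cite{Four26a,Four26b}.

A central difficulty with arbitrary metrics is that min-max may return a multiple of a surface of the following kind.

\begin{defn}\label{def:degmax}
A closed, connected, orientable, two-sided, embedded minimal surface $\Sigma$ in a Riemannian $3$-manifold is a \emph{degenerate maximum} if it is stable and has an expanding neighborhood. The latter means that a neighborhood of $\Sigma$ is foliated by graphs $\Sigma_t$ over $\Sigma=\Sigma_0$ whose mean curvature vectors, for $t\ne0$, are nowhere zero and point away from $\Sigma$.
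\end{defn}

The basic example is the sphere $\{x_4=0\}$ in the convex hypersurface
\begin{equation}\label{eq:example}
x_1^2+x_2^2+x_3^2+(x_4/a)^4=1
\end{equation}
of $\R^4$. For large $a$, Wang-Zhou \cite{WZ22} showed that the second width is achieved only by this sphere with multiplicity two. So a degenerate maximum can absorb min-max classes that would otherwise give new spheres, and it is natural to ask how many minimal spheres such a metric really has.

In this paper we show that, for a large class of metrics, there are infinitely many. Under non-negative Ricci curvature, the setting of \cite{WZ22}, we obtain the following.

\begin{thm}\label{thm:ricci}
Let $g$ be a metric on $S^3$ with $\Ric_g\ge0$ that admits a stable embedded minimal sphere. Then $(S^3,g)$ contains embedded minimal spheres of arbitrarily large area.
\end{thm}

When $\Ric>0$, embedded minimal spheres have bounded area and form a compact space, by Choi-Wang \cite{CW83} and Choi-Schoen \cite{CS85}. By Theorem \ref{thm:ricci}, both conclusions fail for \emph{every} metric with $\Ric\ge0$ that has a stable sphere. No symmetry is needed. For instance, in \eqref{eq:example} one may replace $x_1^2+x_2^2+x_3^2$ by any smooth proper convex function on $\R^3$ with minimum less than $1$.

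Our method also works without curvature assumptions.

\begin{thm}[Infinitely many minimal spheres I]\label{thm:I}
Suppose that $(S^3,g)$ contains a sphere $\Sigma$ that is a degenerate maximum, and that no two disjoint stable embedded minimal spheres both intersect $\Sigma$. Then $(S^3,g)$ contains infinitely many embedded minimal spheres.
\end{thm}

Theorem \ref{thm:I} allows any configuration of stable spheres disjoint from $\Sigma$. The next theorem makes no assumption on other minimal surfaces or on the ambient manifold, and it locates the new surfaces. In exchange, the metric has to be generic away from $\Sigma$.

\begin{thm}[Infinitely many minimal spheres II]\label{thm:II}
Let $\Sigma$ be a degenerate maximum in a closed Riemannian $3$-manifold $(M,g)$. Let $\cM$ be the space of smooth metrics that agree with $g$ to infinite order along $\Sigma$. Then for a $C^\infty$-residual set of metrics in $\cM$, every neighborhood of $\Sigma$ contains infinitely many closed, connected, embedded minimal surfaces. If $\Sigma$ is a sphere, they can be taken to be spheres.
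\end{thm}

\begin{rmk}
We do not know whether the hypothesis on stable spheres can be dropped from Theorem \ref{thm:I}, or whether the conclusion of Theorem \ref{thm:II} always holds for $g$ itself.
\end{rmk}

Embedded minimal spheres of unbounded Morse index were constructed in special metrics by Hass-Norbury-Rubinstein \cite{HNR03} and Colding-De Lellis \cite{CD05}. Bettiol-Piccione \cite{BP21} found arbitrarily many minimal spheres in sufficiently elongated ellipsoids of revolution. These constructions rely on rotational symmetry.

\subsection{Main ideas}
The strategy comes from the theory of closed geodesics. Bangert-Klingenberg \cite{BK83} and Hingston \cite{Hin93} showed that the local homology of a high iterate of certain degenerate geodesics dies slightly above its own level. An arithmetic argument then gives infinitely many closed geodesics. For us, the $k$-th iterate is $\Sigma$ with multiplicity $k$.

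\subsubsection{Theorems \ref{thm:ricci} and \ref{thm:I}}
Let $A$ be the area of $\Sigma$. We join $k$ leaves $\Sigma_{t_1},\dots,\Sigma_{t_k}$ by $k-1$ necks of radius $r$, which gives a $(k+1)$-parameter family. Multi-parameter families built from such a foliation, and relative min-max for them, were used before in \cite{WZ26}. We prove that for all large $k$ the width $\bL_k$ of our family satisfies
\begin{equation}\label{eq:window}
kA<\bL_k\le kA+C/k .
\end{equation}
The upper bound holds because many leaves in a fixed neighborhood are close together on average, so the necks are cheap to open. For the lower bound, place the leaves at distance about $\rho$ from each other. By degeneracy this saves only $O(\rho^3)$ in area, while we show that opening a hole between them costs more than that. This reverses the catenoid estimate of Ketover-Marques-Neves \cite{KMN20}. Such a reversal was found for two-sheeted minimal surfaces in \cite{WZ22}; we need it for arbitrary surfaces.

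By the multiplicity one theorem of \cite{WZ23}, only stable components can be repeated in a cycle realizing $\bL_k$. The multiples of one number can land in the intervals \eqref{eq:window} only for a set of $k$ of density zero, and this leads to infinitely many spheres. Stable spheres disjoint from $\Sigma$ are removed using Song's cylindrical ends \cite{Son23}.

\subsubsection{Theorem \ref{thm:II}}
Both bounds in \eqref{eq:window} are independent of the metric away from $\Sigma$. If we inflate the metric there, the width hardly moves, so its derivative is small at some time. At that time the min-max surface has almost no area far from $\Sigma$, and hence stays near $\Sigma$. Differentiating min-max values in this way is an idea of Struwe \cite{Str88} and, for widths, of Marques-Neves-Song \cite{MNS19}.

\subsection{Organization}
In \S\ref{sect:prelim} we collect preliminary material, and in \S\ref{sect:stack} we construct the family. In \S\ref{sect:minmax} we prove \eqref{eq:window}. Theorems \ref{thm:ricci}, \ref{thm:I} and \ref{thm:II} are proved in \S\ref{sect:ricci}, \S\ref{sect:I} and \S\ref{sect:II}. The proofs of three technical propositions are given in \S\ref{sect:technical}.

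\part{Preparation work}

\section{Preliminaries}\label{sect:prelim}

Metrics are smooth. Unless stated otherwise, surfaces are smooth, closed and embedded.

\subsection{Notations}
\begin{itemize}
\item $|S|$ or $|S|_h$: the area of $S$ in the metric $h$.
\item A \emph{minimal cycle}: a sum $V=\sum_jm_j\Gamma_j$ of finitely many disjoint connected minimal surfaces with positive integer multiplicities. Its mass is $\sum_jm_j|\Gamma_j|$.
\item $\mathcal S_\gamma$: the space of connected surfaces of genus $\gamma$ in $S^3$, with the smooth topology.
\end{itemize}

\subsection{Simon-Smith min-max theory}
Let $X$ be homeomorphic to a cube, and let $\Phi:X\to\mathcal S_\gamma$ be continuous. For a metric $h$ on $S^3$, put
\[
\bL_h(\Phi)\coloneqq\inf_\Psi\max_{x\in X}|\Psi(x)|_h ,
\]
where $\Psi$ ranges over the maps homotopic to $\Phi$ relative to $\partial X$. We use the min-max theorem in the form proved by Wang-Zhou.

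\begin{thm}[{\cite[Theorem B and \S7]{WZ23}}]\label{thm:SS}
If $\bL_h(\Phi)>\max_{\partial X}|\Phi|_h$, then there is a minimal cycle $\sum_jm_j\Gamma_j$ in $(S^3,h)$ of mass $\bL_h(\Phi)$ such that each $\Gamma_j$ has genus at most $\gamma$, and $m_j=1$ whenever $\Gamma_j$ is unstable.
\end{thm}

\subsection{Tubes}
Let $\Sigma$ be a closed connected orientable surface, and consider a metric
\[
g=\varphi^2dt^2+g_t\quad\text{on}\quad T=\Sigma\times[-\delta_0,\delta_0].
\]
Write $\Sigma_t=\Sigma\times\{t\}$, identify $\Sigma$ with $\Sigma_0$, and put $A\coloneqq|\Sigma|$. Let $J(\cdot,t)$ be the ratio of the area forms of $g_t$ and $g_0$. Then $\partial_t\log J=\varphi H$, where $H=\dv\nu$ and $\nu=\varphi^{-1}\partial_t$. The mean curvature vector of $\Sigma_t$ is $-H\nu$.

\begin{defn}\label{def:tube}
We call $(T,g)$ an \emph{admissible tube} over $\Sigma$ if
\begin{enumerate}[(T1)]
\item $1-C_0|t|^3\le J\le1$ for some constant $C_0$;
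\item $|\Sigma_{-\delta_0}|<A$ and $|\Sigma_{\delta_0}|<A$.
\end{enumerate}
\end{defn}

These conditions are unaffected by a smooth reparametrization of $t$ fixing $0$. After a linear one, we may and will assume that
\begin{equation}\label{eq:lapse}
g_t\le\varphi^2g_0\quad\text{on }T.
\end{equation}

\begin{lem}\label{lem:tube}
Every neighborhood of a degenerate maximum $\Sigma$ contains an admissible tube over $\Sigma$.
\end{lem}

\begin{proof}
Let $t$ be the parameter of the foliation. The flow of $\nabla t/|\nabla t|^2$ puts the metric in the form above, for any small $\delta_0$. By assumption $tH<0$ for $t\ne0$, so $J<1$ for $t\ne0$.

Let $L$ be the Jacobi operator of $\Sigma$. At $t=0$ we have $L\varphi=-\partial_tH\ge0$. Let $\psi>0$ satisfy $L\psi=-\lambda_1\psi$, where $\lambda_1\ge0$ by stability. Then
\[
0\le\int_\Sigma\psi L\varphi=-\lambda_1\int_\Sigma\psi\varphi\le0 .
\]
So $L\varphi=0$. Hence $H=O(t^2)$ and $J=1+O(|t|^3)$.
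\end{proof}

\subsection{A counting lemma}
The following is the arithmetic step, as in \cite{Hin93}.

\begin{lem}\label{lem:count}
Fix $A,a,C>0$ and $b\in\R$. The set of positive integers $k$ for which
\[
kA<ma+b\le kA+C/k\quad\text{for some integer }m
\]
has density zero.
\end{lem}

\begin{proof}
For large $k$, the condition says that the fractional part of $(b-kA)/a$ lies in $(0,C/(ak)]$. If $A/a$ is rational, this fractional part takes finitely many values, so the condition fails for large $k$. Otherwise the fractional parts are equidistributed, and the upper density is at most $\varepsilon$ for every $\varepsilon>0$.
\end{proof}

\section{Stacked surfaces}\label{sect:stack}

In this section we fix an admissible tube $T$ over a surface $\Sigma$ of genus $\gamma$. By (T2), we can fix $\delta\in(0,\delta_0)$ with
\[
\beta\coloneqq A-\max\{|\Sigma_{-\delta}|,|\Sigma_\delta|\}>0 .
\]
Let $D(p,r)$ denote a geodesic disc in $(\Sigma,g_0)$. Fix $p_0,p_1\in\Sigma$ and $r_0>0$ such that:
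\begin{itemize}
\item $2r_0$ is less than the injectivity radius, and $D(p_0,2r_0)\cap D(p_1,2r_0)=\emptyset$;
\item $r^2\le|D(p_j,r)|\le4r^2$ for $r\le r_0$;
\item $D_*\coloneqq D(p_0,r_0)\cup D(p_1,r_0)$ has area at most $A/8$.
\end{itemize}

\subsection{The family}
Let $k\ge3$, and let $0<\eta<\min\{r_0,\delta/k\}$. Write $d_i\coloneqq t_{i+1}-t_i$ and define
\[
X\coloneqq\{(t_1,\dots,t_k,r):\ t_1\ge-\delta,\ \ t_k\le\delta,\ \ d_1,\dots,d_{k-1}\ge\eta,\ \ \eta\le r\le r_0\}.
\]
This is the product of a $k$-simplex and an interval. Choose a continuous function $\chi:\R\to[0,r_0]$ with $\chi(\eta)=r_0$ and $\chi=0$ on $[2\eta,\infty)$. For $x\in X$ and $1\le i\le k-1$, put
\[
r_i\coloneqq\max\{r,\chi(d_i)\},\qquad D_i\coloneqq D(p_{i\bmod2},r_i),
\]
and let $D_0=D_k=\emptyset$. Define
\[
S(x)\coloneqq\bigcup_{i=1}^k\big(\Sigma\setminus(D_{i-1}\cup D_i)\big)\times\{t_i\}\ \cup\ \bigcup_{i=1}^{k-1}\partial D_i\times[t_i,t_{i+1}].
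\]
This is a connected, piecewise smooth, embedded surface of genus $k\gamma$.

It bounds a set $E(x)$ in $T$, which we describe by the function $\sigma=2\cdot\mathbf 1_{E(x)}-1$. Put $t_0=-\delta_0$ and $t_{k+1}=\delta_0$. On the layer $\Sigma\times(t_i,t_{i+1})$, $0\le i\le k$,
\begin{equation}\label{eq:sigma}
\sigma=(-1)^i\ \text{ over }\Sigma\setminus D_i,\qquad\sigma=(-1)^{i+1}\ \text{ over }D_i .
\end{equation}

\begin{lem}\label{lem:upper}
There are $k_0$ and $C_2$, depending only on $T$, such that for $k\ge k_0$,
\[
\max_X|S(x)|\le kA+C_2/k+C_2k\eta,\qquad\max_{\partial X}|S(x)|\le kA+C_2k\eta .
\]
\end{lem}

\begin{proof}
There are $C_1,c_1>0$, depending only on $T$, such that the $i$-th neck has area at most $C_1r_id_i$, and the two discs removed for it have total area at least $c_1r_i^2$. If $r_i>r$ then $d_i<2\eta$, so $r_id_i\le rd_i+2r_0\eta$ for every $i$. Since $\sum d_i\le2\delta$ and $r_i\ge r$, we get
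\begin{equation}\label{eq:upper}
|S(x)|\le\sum_{i=1}^k|\Sigma_{t_i}|+\big[2C_1\delta r-c_1(k-2)r^2\big]-c_1\max_ir_i^2+2C_1r_0k\eta .
\end{equation}
The sum is at most $kA$ by (T1), and the bracket is at most
\[
e_k\coloneqq\frac{C_1^2\delta^2}{c_1(k-2)} .
\]
This proves the first bound.

Choose $k_0$ with $e_{k_0}\le\min\{\beta,c_1r_0^2\}$. There are three kinds of faces of $X$.
\begin{enumerate}[(i)]
\item If $t_1=-\delta$ or $t_k=\delta$, then the sum in \eqref{eq:upper} is at most $kA-\beta\le kA-e_k$.
\item If $r=r_0$ or some $d_i=\eta$, then $c_1\max_ir_i^2=c_1r_0^2\ge e_k$.
\item If $r=\eta$, then the bracket is at most $2C_1\delta\eta$.
\end{enumerate}
In each case the second bound follows from \eqref{eq:upper}.
\end{proof}

\subsection{A test map}
For $0<\rho<\delta/k$ and $1\le i\le k$, put
\[
t_i^*\coloneqq(2i-k-1)\rho,\qquad I_i\coloneqq(t_i^*-\rho,t_i^*+\rho).
\]
These intervals are disjoint and lie in $(-k\rho,k\rho)$. For a measurable set $E\subset T$, define $u_i:\Sigma\to[-2\rho,2\rho]$ by
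\[
u_i(y)\coloneqq\int_{I_i}\big(2\cdot\mathbf 1_E(y,t)-1\big)\,dt .
\]
Integrating with respect to $g_0$, define $\Theta(E)\in\R^{k+1}$ by
\[
\Theta_i(E)\coloneqq(-1)^{i-1}\int_\Sigma u_i\quad(1\le i\le k),\qquad
\Theta_{k+1}(E)\coloneqq\sum_{i=1}^k\int_\Sigma(|u_i|-\rho)_+-\rho^4 .
\]
The map $\Theta$ is continuous under $L^1$ convergence of sets. Roughly, $\Theta(E)=0$ says that $\partial E$ has a sheet centered in each slab $\Sigma\times I_i$, and that some sheet is just beginning to tear. The next proposition says that this costs area. Its proof is in \S\ref{sect:proof_lower}.

\begin{prop}\label{prop:lower}
Fix $k$. For all sufficiently small $\rho$, the following holds. If $E$ is the intersection with $T$ of a smooth domain in a $3$-manifold containing $T$, with boundary $S$, and if $\Theta(E)=0$, then
\[
|S\cap T|\ge kA+\rho^3 .
\]
\end{prop}

The boundary of our family links the zero set of $\Theta$.

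\begin{lem}\label{lem:degree}
Suppose that $\rho^3<r_0^2$, $2\eta<\rho$ and $8k\eta^2<\rho^3$. Then the map $\theta(x)\coloneqq\Theta(E(x))$ has no zero on $\partial X$, and $\deg(\theta,X,0)=1$.
\end{lem}

\begin{proof}
If $I_i$ contains none of $t_1,\dots,t_k$, then $u_i$ is identically $2\rho$ or identically $-2\rho$ outside $D_*$. In that case $|\theta_i(x)|\ge2\rho(A-2|D_*|)>0$. So at a zero of $\theta$, each of the $k$ intervals contains some $t_j$, which means that $t_i\in I_i$ for all $i$.

Now suppose that $t_i\in I_i$ for all $i$. By \eqref{eq:sigma},
\begin{equation}\label{eq:ui}
(-1)^{i-1}u_i=2(t_i-t_i^*)\ \text{ outside }D_{i-1}\cup D_i,\qquad|u_i|=2\rho\ \text{ on }D_{i-1}\cup D_i .
\end{equation}
Hence
\begin{equation}\label{eq:thetai}
|\theta_i(x)-2A(t_i-t_i^*)|\le4\rho|D_*|\le\rho A/2 .
\end{equation}
So every zero of $\theta$ satisfies $|t_i-t_i^*|\le\rho/4$ for all $i$, and lies in the box
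\[
Q\coloneqq\prod_{i=1}^k[t_i^*-\rho/2,t_i^*+\rho/2]\times[\eta,r_0]\subset X .
\]

By \eqref{eq:thetai}, $\pm\theta_i>0$ on the face $t_i=t_i^*\pm\rho/2$ of $Q$. On $Q$ we have $d_i\ge\rho>2\eta$, so $r_i=r$, and \eqref{eq:ui} gives
\[
\theta_{k+1}(x)=2\rho\sum_{i=1}^{k-1}|D_i|-\rho^4 .
\]
This is negative at $r=\eta$ and positive at $r=r_0$. Thus all zeros of $\theta$ are interior to $Q$. Moreover, the linear homotopy from $\theta$ to the map $x\mapsto x-x_Q$, where $x_Q$ is the center of $Q$, has no zero on $\partial Q$. So the degree is $1$.
\end{proof}

\part{Main arguments}

\section{A min-max theorem}\label{sect:minmax}

\begin{thm}\label{thm:minmax}
Let $T$ be an admissible tube over a surface of genus $\gamma$ and area $A$. There are constants $k_0,C$, and for each $k\ge k_0$ a continuous family $\Phi_k$ of connected surfaces of genus $k\gamma$ in $T$, parametrized by a $(k+1)$-cube $X$, with the following property. Whenever $T$ is isometrically embedded in a Riemannian $3$-sphere $(S^3,h)$,
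\[
\max\Big\{kA,\ \max_{\partial X}|\Phi_k|\Big\}<\bL_h(\Phi_k)\le kA+C/k<(k+1)A .
\]
In particular, $(S^3,h)$ contains a minimal cycle of mass $\bL_h(\Phi_k)$ whose components have genus at most $k\gamma$ and whose unstable components have multiplicity one.
\end{thm}

\begin{proof}
Take $k_0$ and $C_2$ from Lemma \ref{lem:upper}, put $C=2C_2$, and enlarge $k_0$ so that $C/k_0<A$. Given $k\ge k_0$, choose first $\rho$ and then $\eta$ so small that Proposition \ref{prop:lower} and Lemma \ref{lem:degree} apply, and
\[
C_2k\eta<\min\{\rho^3,C_2/k\}.
\]

In polar coordinates around $p_0$ or $p_1$, each edge of $S(x)$ is obtained by rotating a right-angled corner. Round all these corners by one fixed smooth profile, at a scale $\eta'\ll\eta$. This gives smooth surfaces $\Phi_k(x)$, bounding sets $E'(x)\subset T$ and depending continuously on $x$. As $\eta'\to0$, the changes in area and in the enclosed sets tend to zero uniformly in $x$. So for small $\eta'$,
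\begin{equation}\label{eq:Phi}
\max_X|\Phi_k|\le kA+C/k,\qquad\max_{\partial X}|\Phi_k|<kA+\rho^3,
\end{equation}
and $x\mapsto\Theta(E'(x))$ still has no zero on $\partial X$ and has degree $1$.

Now let $T\subset(S^3,h)$. Each $E'(x)$ is the intersection with $T$ of one of the two domains bounded by $\Phi_k(x)$. Let $\Psi$ be homotopic to $\Phi_k$ relative to $\partial X$. Following these domains along the homotopy, we obtain domains $\Omega(x)$, continuous in $L^1$, such that $\partial\Omega(x)=\Psi(x)$ for all $x$ and $\Omega(x)\cap T=E'(x)$ for $x\in\partial X$.

Since the degree depends only on boundary values, $\Theta(\Omega(x)\cap T)=0$ for some $x$. By Proposition \ref{prop:lower}, $|\Psi(x)|_h\ge kA+\rho^3$. Hence $\bL_h(\Phi_k)\ge kA+\rho^3$. Together with \eqref{eq:Phi}, this proves the inequalities. The last assertion follows from Theorem \ref{thm:SS}.
\end{proof}

\begin{rmk}
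In the hypersurface \eqref{eq:example} with $a\ge1$, any two minimal surfaces intersect and $\{x_4=0\}$ is the only stable one \cite[\S3]{WZ22}. So for \emph{every} large $k$, Theorem \ref{thm:minmax} gives a minimal sphere with area in $(4\pi k,4\pi k+C/k]$.
\end{rmk}

\section{Proof of Theorem \ref{thm:ricci}}\label{sect:ricci}

Let $\Sigma$ be a stable minimal sphere in $(S^3,g)$, where $\Ric_g\ge0$, and let $A=|\Sigma|$.

\medskip
\noindent\textbf{Part 1. Stable spheres.}
We use three standard facts.
\begin{enumerate}[(a)]
\item A stable minimal sphere is totally geodesic and has $\Ric(\nu,\nu)=0$, so its Jacobi operator is the Laplacian.
\item The region between two disjoint minimal spheres is a Riemannian product. In particular, the two spheres are stable and have the same area.
\item For each $\Lambda$, the stable minimal spheres of area at most $\Lambda$ form a compact set in the smooth topology, and their areas take finitely many values.
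\end{enumerate}
Fact (a) is the stability inequality for the constant function, and (b) is Kasue's splitting theorem \cite{Kas83}.

To see (c), take a sequence $S_i$ of such spheres. By (a), a subsequence converges smoothly, a priori with multiplicity, to a connected embedded surface $S$. Since $S$ is two-sided and each $S_i$ is connected and embedded, $S_i$ is a single graph over $S$ for large $i$. So $S$ is a stable minimal sphere. If $S_i\ne S$, the normalized graph functions subconverge smoothly to a non-zero Jacobi field, which is constant by (a). Then $S_i$ is disjoint from $S$ for large $i$, and $|S_i|=|S|$ by (b). This proves (c).

\medskip
\noindent\textbf{Part 2. An admissible tube.}
Use normal exponential coordinates $g=dt^2+g_t$ from $\Sigma$. On any interval around $0$ where they define an embedding,
\[
\partial_tH=-|\mathrm{I\!I}|^2-\Ric(\nu,\nu)\le0 ,
\]
where $\mathrm{I\!I}$ is the second fundamental form of $\Sigma_t$. By (a), $H=\partial_tH=0$ at $t=0$. So $J$ is non-increasing in $|t|$ on each side, and (T1) holds on compact subintervals.

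Consider the minimal spheres that either equal $\Sigma$ or lie strictly on its positive side. By (b) and (c), one of them is at maximal distance $t_+\ge0$ from $\Sigma$. By (b), the coordinates embed $\Sigma\times[0,t_++\varepsilon]$ for some $\varepsilon>0$. If $|\Sigma_{t_++\varepsilon}|=A$, then $J\equiv1$ on this region. Then $\Sigma_{t_++\varepsilon/2}$ is minimal, contrary to the choice of $t_+$. So $|\Sigma_{t_++\varepsilon}|<A$. Arguing likewise on the negative side and reparametrizing $t$, we obtain an admissible tube over $\Sigma$.

\medskip
\noindent\textbf{Part 3. Counting.}
Suppose that all minimal spheres have area at most $\Lambda$. For each large $k$, Theorem \ref{thm:minmax} gives a minimal cycle $V_k$ consisting of spheres, with mass in $(kA,kA+C/k]$.

If $V_k$ has an unstable component, then by (b) this is its only component, and it has multiplicity one. This is impossible once $kA\ge\Lambda$. So all components of $V_k$ are stable, and by (b) they have a common area $a$. Thus the mass of $V_k$ is $ma$ for an integer $m$, and by (c) the number $a$ lies in a finite set independent of $k$. By Lemma \ref{lem:count}, this can happen only for a set of $k$ of density zero. This contradiction proves Theorem \ref{thm:ricci}. \qed

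\section{Proof of Theorem \ref{thm:I}}\label{sect:I}

Suppose that $(S^3,g)$ has only finitely many minimal spheres.

Each side of a minimal sphere $\Gamma$ is foliated near $\Gamma$ by graphs, each of which is minimal or has nowhere vanishing mean curvature. If the first Jacobi eigenvalue is non-zero, one uses its eigenfunction; for the other case, see \cite[Lemma 11]{Son23}. By finiteness, the leaves close to $\Gamma$ are not minimal. So each side of $\Gamma$ is either \emph{contracting}, meaning that the mean curvature vectors of the nearby leaves point towards $\Gamma$, or \emph{expanding}, meaning that they point away from $\Gamma$.

\medskip
\noindent\textbf{Part 1. Cutting.}
Call a compact connected domain $U\subset S^3$ a \emph{core} if $\Sigma\subset\inte U$ and each component of $\partial U$ is a minimal sphere whose side in $U$ is contracting. For example, $S^3$ is a core. Choose a core $U$ whose interior contains as few minimal spheres as possible.

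\begin{claim}\label{claim:meet}
Every minimal sphere in $\inte U$ intersects $\Sigma$.
\end{claim}

\begin{proof}
A sphere $\Gamma$ disjoint from $\Sigma$ bounds an open ball $B_\Gamma$ disjoint from $\Sigma$. If the claim fails, choose a minimal sphere $\Gamma\subset\inte U$ disjoint from $\Sigma$ for which $B_\Gamma$ is maximal under inclusion.

If the side of $\Gamma$ facing $\Sigma$ is contracting, then $U\setminus B_\Gamma$ is a core with fewer interior minimal spheres. So this side is expanding. Let $R$ be the part of $U$ between $\Sigma$ and $\Gamma$, with thin foliated collars of $\Sigma$ and $\Gamma$ removed. Its boundary consists of two strictly mean convex spheres $\Sigma'$ and $\Gamma'$, and possibly some components of $\partial U$.

Minimize area in $R$ in the isotopy class of $\Gamma'$. By Meeks-Simon-Yau \cite[Theorem 1 and \S6]{MSY82}, this gives disjoint minimal spheres in $R$, some of which add up to the mod $2$ homology class of $\Gamma'$. An arc from $\Gamma'$ to $\Sigma'$ through $\inte R$ has odd intersection number with one of them, say $\Gamma''$. So $\Gamma''$ separates $\Gamma$ from $\Sigma$, and is not a component of $\partial U$. By the maximum principle, $\Gamma''\subset\inte R$. Then $B_{\Gamma''}\supsetneq B_\Gamma$, which is a contradiction.
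\end{proof}

\medskip
\noindent\textbf{Part 2. Closing up the core.}
The next proposition is a version of Song's cylindrical extension \cite{Son23}, which was used for spheres in \cite{WZ23}. We prove it in \S\ref{sect:proof_cyl}.

\begin{prop}\label{prop:cyl}
Let $U$ be a core, let $K\subset\inte U$ be compact, and let $\Lambda>0$. There are a Riemannian $3$-sphere $(N,h)$ and an open set $U'$ with $K\subset U'\subset\inte U$, such that $(U',g)$ is isometrically embedded in $N$ and contains every minimal sphere of $N$ of area at most $\Lambda$.
\end{prop}

\noindent\textbf{Part 3. Counting.}
By Lemma \ref{lem:tube}, fix an admissible tube $T\subset\inte U$ over $\Sigma$. Take $k_0$ and $C$ from Theorem \ref{thm:minmax}; they depend only on $T$. For each $k\ge k_0$, apply Proposition \ref{prop:cyl} with $K=T$ and $\Lambda=(k+1)A$, and then apply Theorem \ref{thm:minmax} in $(N,h)$.

We obtain a minimal cycle $V_k$ of spheres in $(\inte U,g)$, with mass in $(kA,kA+C/k]$, whose unstable components have multiplicity one. The components of $V_k$ are disjoint, and by Claim \ref{claim:meet} they all intersect $\Sigma$. By hypothesis, at most one of them is stable.

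Hence the mass of $V_k$ is $ma+b$, where $m\ge0$ is an integer, $a$ is the area of a stable minimal sphere, and $b$ is a sum of areas of distinct minimal spheres. There are only finitely many such pairs $(a,b)$. By Lemma \ref{lem:count}, the integers $k\ge k_0$ form a set of density zero, which is absurd. This proves Theorem \ref{thm:I}. \qed

\section{Proof of Theorem \ref{thm:II}}\label{sect:II}

We need to differentiate the width along a fixed path of metrics. For generic paths, such a formula was proved for the volume spectrum in \cite{MNS19}. The version below needs no genericity, and is proved in \S\ref{sect:proof_slope}.

\begin{prop}\label{prop:slope}
Let $h$ be a metric on $S^3$, let $f\ge0$ be smooth, and put $h_s=(1+sf)h$. For each $s\in(0,1)$, let $V_s=\sum_jm_{s,j}\Gamma_{s,j}$ be a minimal cycle for $h_s$, with mass $\bL(s)$. If $\bL$ is non-decreasing, then for almost every $s$,
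\[
\bL'(s)=\sum_jm_{s,j}\int_{\Gamma_{s,j}}f\,dA_h .
\]
\end{prop}

Let $O$ be an open neighborhood of $\Sigma$. Let $\cU(O)\subset\cM$ be the set of metrics that admit a connected non-degenerate minimal surface $\Gamma\subset O$ with $\Gamma\ne\Sigma$, where we require $\Gamma$ to be a sphere if $\Sigma$ is. This set is open by the implicit function theorem. We will show that it is dense.

The metrics that equal $g$ near $\Sigma$ are dense in $\cM$. Indeed, a tensor vanishing to infinite order along $\Sigma$ is the smooth limit of its cut-offs away from $\Sigma$. So it suffices to approximate one such metric $g_1$. Note that $\Sigma$ is a degenerate maximum for $g_1$.

\medskip
\noindent\textbf{Part 1. Localization.}
Choose closed product neighborhoods $T\Subset T_1\Subset T_2\subset O$ of $\Sigma$, such that $(T,g_1)$ is an admissible tube. Embed $T_2$ in $S^3$, and extend $g_1|_{T_2}$ to a metric $h$ on $S^3$. Let $f:T_2\to[0,1]$ be smooth, with $f=0$ on $T$ and $f=1$ outside $T_1$. Extend $f$ by $1$ to both $M$ and $S^3$, and put $h_s=(1+sf)h$.

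By the monotonicity formula, there is $a_0>0$ such that for every $s\in[0,1]$ and every $h_s$-minimal surface $\Gamma$,
\begin{equation}\label{eq:a0}
\Gamma\not\subset\inte T_2\quad\Longrightarrow\quad\int_\Gamma f\,dA_h\ge a_0 .
\end{equation}

All the metrics $h_s$ agree on $T$, so Theorem \ref{thm:minmax} applies to them with the same $k_0$, $C$ and $\Phi_k$. Given $s_0\in(0,1)$, fix $k\ge k_0$ with $C/k<a_0s_0$. The function $\bL(s)\coloneqq\bL_{h_s}(\Phi_k)$ is non-decreasing, takes values in $(kA,kA+C/k]$, and is the mass of a minimal cycle $V_s$ as in Theorem \ref{thm:minmax}. Hence
\[
\int_0^{s_0}\bL'(s)\,ds\le C/k<a_0s_0 .
\]
By Proposition \ref{prop:slope} and \eqref{eq:a0}, there is $s\in(0,s_0)$ for which $V_s$ is supported in $\inte T_2$.

The mass of $V_s$ is not an integer multiple of $A$, so $V_s$ has a component $\Gamma\ne\Sigma$. It is a sphere if $\Sigma$ is. We may view $\Gamma$ as a minimal surface in $O$ for the metric $g_2\coloneqq(1+sf)g_1\in\cM$. As $s_0$ was arbitrary, $g_2$ can be taken arbitrarily close to $g_1$.

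\medskip
\noindent\textbf{Part 2. Metric perturbations.}
We make $\Gamma$ non-degenerate by a local version of the perturbation in \cite{IMN18}. Let $\psi\ge0$ be a smooth function which is positive at some point of $\Gamma\setminus\Sigma$, and is supported in a small ball around that point disjoint from $\Sigma$. Let $d$ be the distance to $\Gamma$.

The metric $e^{2\varepsilon\psi d^2}g_2$ lies in $\cM$, and $\Gamma$ is minimal for it. The second variation form increases by $4\varepsilon\int_\Gamma\psi u^2$. By unique continuation for eigenfunctions, every Jacobi eigenvalue is strictly increasing in $\varepsilon$. So $\Gamma$ is non-degenerate for all small $\varepsilon>0$. This shows that $\cU(O)$ is dense.

Finally, $\cM$ is an open subset of a closed affine subspace of a Fr\'echet space, so it is a Baire space. Let $O_j$ be the $1/j$-neighborhood of $\Sigma$. A metric in the residual set $\bigcap_j\cU(O_j)$ has a connected minimal surface $\Gamma_j\ne\Sigma$ in each $O_j$, which is a sphere if $\Sigma$ is. A fixed connected surface other than $\Sigma$ lies in only finitely many $O_j$. So every neighborhood of $\Sigma$ contains infinitely many distinct $\Gamma_j$. This proves Theorem \ref{thm:II}. \qed

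\section{Technical ingredients}\label{sect:technical}

\subsection{Proof of Proposition \ref{prop:lower}}\label{sect:proof_lower}
Put $S_i\coloneqq S\cap(\Sigma\times I_i)$. Let $\mu$ be the area measure of $S$ in the product metric $g_0+dt^2$, and let $(n_\Sigma,n_t)$ be its outer unit normal in this metric. We identify $n_\Sigma$ with a covector using $g_0$. By \eqref{eq:lapse}, the density of the $g$-area with respect to $\mu$ is
\[
J\big(n_t^2+\varphi^2g_t^{-1}(n_\Sigma,n_\Sigma)\big)^{1/2}\ge J .
\]
So by (T1),
\begin{equation}\label{eq:compare}
|S\cap T|\ge(1-C_0k^3\rho^3)\sum_{i=1}^k\mu(S_i).
\end{equation}

\medskip
\noindent\textbf{Step 1. An inequality in each slab.}
Let $G_i\coloneqq\{|u_i|<2\rho\}$. If $y\in G_i$, then the segment $\{y\}\times I_i$ meets both $E$ and its complement, and hence meets $S$. By the area formula, for every Borel set $B\subset\Sigma$,
\[
\int_{S_i\cap(B\times I_i)}|n_t|\,d\mu\ge|B\cap G_i| .
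\]
For a vector field $Y$ on $\Sigma$, the divergence theorem gives $\int_\Sigma u_i\dv Y=2\int_{S_i}\langle Y,n_\Sigma\rangle\,d\mu$. So $u_i$ has bounded variation, and
\[
\int_{S_i\cap(B\times I_i)}|n_\Sigma|\,d\mu\ge\tfrac12|Du_i|(B).
\]
For $\lambda\in[0,1]$, the Cauchy-Schwarz inequality gives $1\ge\lambda|n_\Sigma|+(1-\lambda^2)|n_t|$. Using this over $B$, and $1\ge|n_t|$ over $\Sigma\setminus B$, we get
\begin{equation}\label{eq:slab}
\mu(S_i)\ge|G_i|+\frac\lambda2|Du_i|(B)-\lambda^2|B| .
\end{equation}
In particular $\mu(S_i)\ge|G_i|$. Moreover, $(|u_i|-\rho)_+=\rho$ outside $G_i$, so $\Theta_{k+1}(E)=0$ implies
\begin{equation}\label{eq:holes}
\sum_{i=1}^k|G_i|\ge kA-\rho^3 .
\end{equation}

\medskip
\noindent\textbf{Step 2. The gain in one slab.}
Since $\Theta_{k+1}(E)=0$ and $(|u_i|-\rho)_+\le\rho$, there is an $i$ with $|\{|u_i|>\rho\}|\ge\rho^3/k$. Choose $u=\pm u_i$ so that $v(z)\coloneqq|\{u>z\}|$ satisfies
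\[
v(\rho)\ge\frac{\rho^3}{2k} .
\]
As $\int_\Sigma u=0$ and $u\ge-2\rho$, we also have $v(\rho/2)\le4A/5$.

Put $m\coloneqq\lceil\log(2kA\rho^{-3})\rceil$, so that $v(\rho/2)\le e^mv(\rho)$. Divide $[\rho/2,\rho]$ into $m$ intervals of length $\ell=\rho/(2m)$. One of them, say $[z_0,z_0+\ell]$, satisfies
\[
v(z_0)\le e\,w,\qquad\text{where}\quad w\coloneqq v(z_0+\ell)\ge\frac{\rho^3}{2k} .
\]

Let $B$ be the set of points at which $\{u>z_0\}$ has positive upper density. Then $|B|=v(z_0)\le e\,w$, and $B$ contains the essential boundary of $\{u>z\}$ for every $z\ge z_0$. By the isoperimetric inequality on $\Sigma$, there is $c_0>0$ such that any set of area $v\le4A/5$ has perimeter at least $c_0\sqrt v$. So the coarea formula \cite[Theorem 3.40]{AFP00} gives
\[
|Du|(B)\ge\int_{z_0}^{z_0+\ell}c_0\sqrt{v(z)}\,dz\ge c_0\ell\sqrt w .
\]

Take $\lambda=\rho^{7/4}w^{-1/2}$. Then $\lambda\le\sqrt{2k}\,\rho^{1/4}\le1$ for small $\rho$, and \eqref{eq:slab} yields
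\[
\mu(S_i)\ge|G_i|+\frac{c_0}{4m}\rho^{11/4}-e\,\rho^{7/2} .
\]
Adding the other slabs, and using \eqref{eq:compare} and \eqref{eq:holes},
\[
|S\cap T|\ge(1-C_0k^3\rho^3)\Big(kA-\rho^3+\frac{c_0}{4m}\rho^{11/4}-e\,\rho^{7/2}\Big).
\]
Since $k$ is fixed and $m=O(|\log\rho|)$, the right-hand side is at least $kA+\rho^3$ for all small $\rho$. \qed

\subsection{Proof of Proposition \ref{prop:cyl}}\label{sect:proof_cyl}
If $\partial U=\emptyset$, take $(N,h)=(S^3,g)$ and $U'=S^3$. Otherwise we proceed as follows.

\medskip
\noindent\textbf{Step 1. The metrics.}
Extend the contracting foliation across $\partial U$. On a collar $\partial U\times[-\tau,\tau]$ disjoint from $K$, write
\[
g=\varphi^2dt^2+J\hat g_t ,
\]
where $U$ is the side $t\ge0$ and each $\hat g_t$ has the area form of $\partial U$. Thus $J=1$ and $\partial_tJ=0$ at $t=0$, and $\partial_tJ>0$ for $0<t\le\tau$. Modify $\varphi$ and $\hat g_t$ for $t<-\tau/2$, keeping this area form, so that they are defined for all $t\le\tau$ and are independent of $t$ for $t\le-\tau$.

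Let $\kappa:\R\to(0,\infty)$ be smooth, with $\kappa'>0$, $\kappa(t)=t$ for $t\ge1$, and $\kappa(t)=e^t$ for $t\le-1$. Let $W\coloneqq U\cup(\partial U\times(-\infty,0])$. For $0<\varepsilon<\tau$, define a metric $h_\varepsilon$ on $W$ by
\[
h_\varepsilon\coloneqq\varphi^2dt^2+J\big(\cdot,\varepsilon\kappa(t/\varepsilon)\big)\hat g_t\quad\text{on }\{t\le\tau\},
\]
and $h_\varepsilon=g$ elsewhere. Define $h_0$ in the same way, using $J(\cdot,\max\{t,0\})$. Since $\partial_tJ=O(t)$, we have:
\begin{enumerate}[(i)]
\item $h_\varepsilon=g$ outside $\{t\le\varepsilon\}$, and $\{t\le c\}$ is strictly mean convex for each $c\le\tau$.
\item The $h_\varepsilon$ are uniformly bounded in $C^2$. They converge to $h_0$ in $C^1$, and locally smoothly on $\{t<0\}$.
\item The metrics $h_0$ and $g$ agree to first order at every point of $U$, and the leaves $\{t=c\}$ with $c<0$ are $h_0$-minimal.
\end{enumerate}

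Let $K_0\coloneqq U\setminus\{t<\tau\}$. By (ii) and the monotonicity formula, there is $R>0$, independent of $\varepsilon$, with the following property. However $W\setminus\{t<-R-1\}$ is closed up, a connected minimal surface of area at most $\Lambda$ that meets $K_0$ cannot reach $\{t=-R\}$.

Cut $W$ at $t=-R-2$ and glue a ball to each boundary sphere, obtaining a $3$-sphere $N$. Extend $t$ as a radial coordinate on these balls. Extend $h_\varepsilon$ so that $\partial_t$ remains orthogonal to the leaves, the metric is Euclidean near the centers, and the area density of the leaves is strictly increasing in $t$. This is possible because the lapse, the conformal class and the area density can be interpolated separately.

Each component of $N\setminus K_0$ is then a ball foliated, away from its center, by strictly mean convex spheres. By the maximum principle, every minimal sphere in $(N,h_\varepsilon)$ meets $K_0$.

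\medskip
\noindent\textbf{Step 2. Confinement.}
We claim that $h=h_\varepsilon$ and $U'=U\setminus\{t\le\varepsilon\}$ work for small $\varepsilon$. If not, there are $\varepsilon_i\to0$ and $h_{\varepsilon_i}$-minimal spheres $\Gamma_i$, of area at most $\Lambda$, that are not contained in $U\setminus\{t\le\varepsilon_i\}$. By Step 1, they meet $K_0$ and lie in a fixed compact subset of $W$.

By (ii) and the Gauss-Bonnet theorem, the second fundamental forms of the $\Gamma_i$ are bounded in $L^2$. So by Allard's compactness theorem, a subsequence converges to an integral varifold $V$, which is stationary for $h_0$. By the monotonicity formula, $\Gamma_i\to\spt V$ in the Hausdorff distance. Hence $\spt V$ is connected and meets both $K_0$ and $\{t\le0\}$.

In $\{t<0\}$, the set $\spt V$ is a smooth properly embedded minimal surface, by the compactness theory of \cite{CS85}. Suppose that the minimum of $t$ on $\spt V$ is negative. By (iii) and the strong maximum principle, a component of a leaf is then both open and closed in $\spt V$. This contradicts connectedness. So $\spt V\subset U$, and by (iii), $V$ is stationary for $g$.

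Now apply the maximum principle for stationary integral varifolds in a domain with minimal boundary \cite[Theorem 4]{Whi10}. It says that $V$ is the sum of a varifold supported on $\partial U$ and a varifold whose support is disjoint from $\partial U$. As $\spt V$ is connected and meets $K_0$, it is disjoint from $\partial U$. But $\spt V$ meets $\{t\le0\}$, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:slope}}\label{sect:proof_slope}
We first reduce to finite dimensions. Let $\Gamma$ be a possibly disconnected $h_{s_0}$-minimal surface. Let $H(s,u)\in C^{0,\alpha}(\Gamma)$ be the $h_s$-mean curvature of the normal graph of $u\in C^{2,\alpha}(\Gamma)$, and let $\pi$ be the $L^2$ projection onto the range of the Jacobi operator. By the implicit function theorem, $\{\pi H(s,u)=0\}$ is a finite-dimensional smooth manifold $Y$ near $(s_0,0)$. It contains all nearby pairs $(s,u)$ whose graph is $h_s$-minimal.

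By separability, countably many such $Y$ cover all pairs consisting of a parameter $s$ and an $h_s$-minimal surface. There are also only countably many choices of multiplicities. So we may fix $Y$ and the multiplicities.

On $Y$ we have three smooth functions: the parameter $s$, the $h_s$-mass $F$, and the integral $P$ of $f$ with respect to $h$, counted with multiplicity. By the first variation formula, the $1$-form
\[
\omega\coloneqq dF-P\,ds
\]
vanishes at every point representing a minimal cycle. Since $\bL$ is differentiable almost everywhere, it suffices to prove the following Sard-type statement.

\begin{claim}
Let $s:Y\to(0,1)$ and $F,P:Y\to\R$ be smooth functions on a $d$-dimensional manifold, and let $\omega=dF-P\,ds$. Let $Z\subset Y$ be a set of points at which $\omega=0$, $F=\bL(s)$, and $\bL'(s)$ exists and differs from $P$. Then $s(Z)$ has measure zero.
\end{claim}

\begin{proof}
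We induct on $d$. If $d=0$, then $Z$ is countable. Let $d\ge1$. By Sard's theorem, we may discard the critical points of $s$. So we may assume that $Z$ lies in a closed cube of a chart in which $s$ is the first coordinate.

Suppose that $\omega$ vanishes only to finite order at $y\in Z$. Then some partial derivative, possibly of order zero, of some coefficient of $\omega$ vanishes at $y$ and has non-zero gradient there. So all such points lie in countably many smooth hypersurfaces, to which the induction hypothesis applies. We may therefore assume that $\omega$ vanishes to infinite order at every point of $Z$.

After splitting $Z$ into countably many pieces, we may also assume that there is $c>0$ such that
\[
\big|\bL(s')-\bL(s(y))-P(y)(s'-s(y))\big|\ge c\,|s'-s(y)|
\]
whenever $y\in Z$ and $|s'-s(y)|\le c$.

Take $y,y'\in Z$ with $|y-y'|\le c$, and integrate $dF=P\,ds+\omega$ along the segment joining them. Since $s$ is linear on the segment and $\omega$ vanishes to infinite order at $y$, Taylor's theorem gives
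\[
c\,|s(y')-s(y)|\le C|y'-y|\,|s(y')-s(y)|+C|y'-y|^{d+1},
\]
with $C$ independent of $y$ and $y'$. Thus $|s(y')-s(y)|\le C'|y'-y|^{d+1}$ whenever $y,y'\in Z$ are sufficiently close.

Dividing the cube into $n^d$ equal cubes, we find that $s(Z)$ has outer measure $O(n^d\cdot n^{-d-1})$. Letting $n\to\infty$ proves the claim.
\end{proof}

This completes the proof of Proposition \ref{prop:slope}.

\end{document}
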